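\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mydef}{Definition}[section]
\newtheorem*{rmk}{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\DD}{\mathcal D}
\newcommand{\kk}{\kappa}
\newcommand{\ep}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\bO}{\overline\Omega}
\newcommand{\XX}{\mathcal X}
\newcommand{\MM}{\mathcal M}
\newcommand{\Aa}{\mathcal A}
\newcommand{\BB}{\mathcal B}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\di}{div}
\numberwithin{equation}{section}

\begin{document}
\title{Global Solutions of the Compressible Euler Equations for a Liquid with Free Surface Boundary and the Incompressible Limit for All Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
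\maketitle

\begin{abstract}
We construct smooth solutions of the compressible Euler equations for a bounded body of liquid in vacuum that exist for all future time and satisfy the Taylor sign condition. The dimension and the sound speed $\kk$ are arbitrary, and no symmetry is assumed. The liquid spreads into a thin sheet, whose limiting shape can be any compact hypersurface, with or without boundary. The estimates are uniform in $\kk$ and give the incompressible limit on an infinite time interval, with the optimal rate. All compatible data within distance $\delta$ of these solutions have lifespan at least a negative power of $\delta$. Finally, we show that global existence cannot in general be extended to nearby data: among spherical shells of given mass and energy there is exactly one global motion, and it is the one we construct.
\end{abstract}
\tableofcontents

\section{Introduction}
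A body of compressible liquid moving in vacuum, without gravity or surface tension, occupies a bounded domain $\DD_t\subset\RR^n$, $n\ge2$. Its velocity $v$ and density $\rho$ satisfy
\begin{equation}\label{E}
D_tv=-\rho^{-1}\p p,\qquad D_t\rho+\rho\di v=0,\qquad D_t=\p_t+v^k\p_k .
\end{equation}
The boundary is carried by the flow, and $p=0$ on it. We take $p=\kk P(\rho)$, where $P$ is smooth, $P'>0$, $P(1)=0$ and $P'(1)=1$. So the density equals $1$ on the boundary, which distinguishes a liquid from a gas. As in \cite{LL} we call $\kk$ the sound speed, although it is really its square.

Lindblad and Luo \cite{LL} proved energy estimates for \eqref{E} that are uniform in $\kk$, and deduced the incompressible limit for a short time. They left open whether a slightly compressible liquid can exist for long times. We study this question in their setting of a bounded body.

\subsection{Enthalpy form}
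Let $h=\int_1^\rho p'(\lambda)\lambda^{-1}d\lambda$ be the enthalpy, and put $\ep=1/\kk$ and $m=n-1$. Then $\log\rho=e(\ep h)$, where $e$ is a fixed function with $e(0)=0$ and $e'>0$. Each statement below involves a bounded range of densities. We may therefore assume that $e\in C^\infty(\RR)$, that $e'$ is bounded below by a positive constant, and that $e',e'',\dots$ are bounded.

Label the particles by the points $y$ of a reference domain $\Om$ whose volume element is the mass. Let $X(t,y)$ be their positions, and write a dot for $\p_t$ at fixed $y$. The equations become
\begin{equation}\label{EL}
F:=(\p X)^T\ddot X+\nabla h=0,\qquad G:=\log\det\p X+e(\ep h)=0,\qquad h|_{\p\Om}=0 ,
\end{equation}
where $\p X$ and $\nabla h$ are derivatives in $y$. The incompressible equations are the case $\ep=0$, or $\kk=\infty$. We write $h=rH$, where $r$ is a defining function of $\Om$ that is positive inside. Then $H>0$ on $\bO$ means that the pressure is positive in the liquid and that the Taylor sign condition holds:
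\begin{equation}\label{RT}
\nabla_{\mathcal N}h<0\quad\text{on }\p\DD_t,\qquad \mathcal N\text{ the exterior unit normal.}
\end{equation}

\subsection{History and background}
The local theory of the incompressible problem goes back to Wu \cite{W1} and, with vorticity, to Christodoulou and Lindblad \cite{CL}. For compressible liquids, local existence was proved by Lindblad \cite{L1,L2}; see also \cite{Tr,GLL}. Hadamard well-posedness was obtained recently by T.~Luo and R.~Zhang \cite{LZh}. The incompressible limit of \cite{LL} was extended in \cite{Lu,DL,WZZ,LZ}. All these results are local in time.

Global solutions are known for incompressible water waves \cite{GMS,W2}. Bounded incompressible bodies admit the explicit ellipsoidal motions of Dirichlet and Ovsyannikov \cite{Ov}, which Sideris \cite{Si2} studied systematically. A compressible liquid has no such affine motions with positive pressure. For gases there are open sets of global expanding solutions \cite{Ser,Gr,HJ,SS}. There the density decays, and the sound speed decays with it. In a liquid the sound speed does not decay, and sound waves stay trapped in the body. To our knowledge, no global solution of \eqref{E} satisfying \eqref{RT} was known for any finite $\kk$.

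Several of our tools are borrowed. Solving backwards from a prescribed asymptotic state is a classical method in dispersive equations \cite{Me}. Sideris \cite{Si2} used it for affine gas flows, and T.~Luo and S.~Yang \cite{LY} prescribe the terminal geometry of a collapsing cavity in an incompressible fluid. The use of Nash--Moser iteration for a liquid, and of Lie derivatives along tangential vector fields, is due to Lindblad \cite{L1,L2}. We use Alinhac's good unknown \cite{Al} and invert the linearization only up to a quadratic error, as in \cite{Ha}. Our iteration is modelled on \cite{SR}. The last section uses the relative energy method \cite{Da}.

\subsection{Energy conservation and spreading sheets}
The energy $\int\rho(\frac12|v|^2+Q)\,dx$, where $Q=\int_1^\rho p(\lambda)\lambda^{-2}d\lambda$, is conserved, and
\[
\frac{d^2}{dt^2}\,\frac12\int_{\DD_t}\rho|x|^2dx=\int_{\DD_t}(\rho|v|^2+np)\,dx .
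\]
If $1\le\rho\le M$, then $0\le Q\le p$, so the right side is at least a fixed multiple of the energy. Work in the frame of the center of mass. As in \cite{Si1}, the diameter of a global solution with positive energy then grows at least linearly, while its volume never exceeds its mass. So a global solution must become thin, and the uniform geometric bounds assumed in \cite{LL} cannot last.

We consider bodies that expand in $m$ directions and have thickness of order $t^{-m}$. The thickness is a convex function of time. Slowing down the two faces then requires a positive pressure between them, and this is the source of \eqref{RT}.

\begin{mydef}
A \emph{final state} $(\Sigma,\beta,Y)$ consists of:
\begin{itemize}
\item a smooth compact connected embedded hypersurface $\Sigma\subset\RR^n$, possibly with boundary, with a unit normal field $N$;
\item a smooth function $\beta$ on $\Sigma$ that is positive in the interior and vanishes to exactly first order on $\p\Sigma$;
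\item an arbitrary smooth map $Y:\Sigma\to\RR^n$.
\end{itemize}
Its reference domain, with the product metric, is
\[
\Om=\{y=(\bar y,z)\in\Sigma\times\RR:\ r(y)>0\},\qquad r=\beta(\bar y)-z^2 .
\]
\end{mydef}
The boundary of $\Om$ is smooth. If $\Sigma$ is a disc then $\Om$ is a ball, as in \cite{LL}. If $\Sigma$ is closed then $\Om$ is a shell.

\begin{mydef}
A \emph{sheet} on $[T,\infty)$, $T\ge1$, with this final state is a smooth solution of \eqref{EL} such that each $X(t,\cdot)$ is an embedding of $\bO$, $H>0$, and
\begin{equation}\label{sheet}
X=t\,\bar y+Y(\bar y)+t^{-m}\,\Xi(1/t,y),\qquad H=t^{-2n}\eta(1/t,y),
\end{equation}
with $\Xi,\eta\in C^\infty([0,1/T]\times\bO)$.
\end{mydef}
We shall see that the equations force $\Xi(0,y)=zN$ and $\eta(0,y)=mn/2$. So $t^{-1}\DD_t$ converges to $\Sigma$, and the thickness is asymptotic to $2\sqrt\beta\,t^{-m}$. The vorticity is nonzero unless the one-form $Y\cdot d\bar y$ is closed.

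\subsection{The main results}
\begin{thm}[Global solutions]\label{T1}
For every final state and every $\kk_0>0$ there is a time $T$ with the following property. For each $\kk\in[\kk_0,\infty]$ there is exactly one sheet $(X^\kk,H^\kk)$ on $[T,\infty)$ with this final state. The functions $\Xi$ and $\eta$ are bounded in $C^\infty$ uniformly in $\kk$.
\end{thm}

\begin{thm}[Incompressible limit for all time]\label{T2}
Let $(X^\infty,H^\infty)$ be an incompressible sheet on any interval $[T,\infty)$. For all sufficiently large $\kk$, the compressible sheet with the same final state exists on this whole interval. For all $i,\alpha$ and all $t\ge T$,
\begin{equation}\label{rate}
|(t\p_t)^i\p_y^\alpha(X^\kk-X^\infty)|\le\frac{C_{i\alpha}}{\kk\,t^{3n-1}},\qquad
|(t\p_t)^i\p_y^\alpha(H^\kk-H^\infty)|\le\frac{C_{i\alpha}}{\kk\,t^{4n}} .
\end{equation}
\end{thm}

\begin{rmk}
The bound for $X$ is optimal both in $\kk$ and in $t$. Indeed, $\det\p X^\infty=1$, while $1-\det\p X^\kk$ is comparable to $\kk^{-1}t^{-2n}r$.
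\end{rmk}

\begin{rmk}
Here is an example. Let $\Om$ be the unit ball, $r=1-|y|^2$, and let $a(1)=1$, $\dot a=(1+ma^{-2n})^{-1/2}$. Dirichlet's spheroid
\[
X^\infty=(a\bar y,\,a^{-m}z),\qquad H^\infty=a\ddot a/2>0,
\]
solves the incompressible equations. Integrating the equation for $a$ gives $a=t+c+t^{1-2n}a_1(1/t)$ with $a_1$ analytic at $0$, so this is a sheet on $[1,\infty)$. Hence every slightly compressible liquid has a global motion that starts $O(1/\kk)$-close to the round ball with velocity $n^{-1/2}(x_1,\dots,x_m,-mx_n)$.
\end{rmk}

The initial data of these solutions are produced by the construction. We next consider prescribed data. Let $\kk<\infty$, and let smooth $X,\dot X,h$ with $G=0$ be given at $t=T$. The equations determine all time derivatives $X_j,h_j$ at $t=T$. The data are \emph{compatible} if every $h_j$ vanishes on $\p\Om$, and we then write $h_j=rH_j$.

\begin{thm}[Lifespan of nearby solutions]\label{T3}
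Let $(X^\kk,H^\kk)$, $\kk<\infty$, be the family of Theorem \ref{T1} or of Theorem \ref{T2}. There are an integer $s_*$ and numbers $\mu,\delta_0>0$, all independent of $\kk$, such that the following holds. If compatible data satisfy
\[
\max_{j\le s_*}\big\|(X_j,H_j)-\p_t^j(X^\kk,H^\kk)(T)\big\|_{C^{s_*}(\bO)}\le\delta\le\delta_0 ,
\]
then \eqref{EL} has a smooth solution with these data on $[T,\delta^{-\mu}]$, for which $X(t,\cdot)$ is an embedding and $H>0$.
\end{thm}

For gases one could hope to replace $\delta^{-\mu}$ by $\infty$. For liquids this is false. A \emph{spherical shell} is a solution $X=R(t,z)\bar y$, where $|\bar y|=1$, $|z|\le1$ and $R>0$. We have normalized the mass using the scaling $(t,x)\mapsto(\lambda t,\lambda x)$, which does not change $\kk$. The equations are
\begin{equation}\label{rad}
\ddot R=-R^m\p_zp,\qquad J:=1/\rho=R^m\p_zR,\qquad p|_{z=\pm1}=0 .
\end{equation}
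We call a shell \emph{global} if $R\in C^2([T,\infty)\times[-1,1])$ and $1\le\rho\le M$ for some $M$. This bound on the density is one of the a priori assumptions of \cite{LL}. Let $E$ be the energy per unit mass.

\begin{thm}[Classification of global shells]\label{T4}
Fix $\kk<\infty$ and $E>0$. There is a global shell with energy $E$. Any two such shells coincide after a time translation, wherever both are defined. For large $t$ each is a sheet, with $\Sigma$ the sphere of radius $\sqrt{2E}$.

In particular, for any initial position $R(T,\cdot)$, at most two initial velocities with energy $E$ produce a global shell.
\end{thm}

No smallness is assumed here. For all other spherical data and every $M$, the solution ceases in finite time to be a $C^2$ shell with $1\le\rho\le M$. Such data can be obtained from a spherical sheet by arbitrarily small smooth changes of the velocity, supported away from the boundary. So, however large $\kk$ is, the set of data with a global solution is nonempty but is not open.

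\begin{rmk}
We do not know whether Theorem \ref{T4} has an analogue without symmetry. In particular, we prove neither stability nor instability for the solutions in the example above.
\end{rmk}

\subsection{Outline of the proof}
In Section \ref{S2} we solve \eqref{EL} in formal powers of $1/t$. This gives approximate solutions whose errors decay faster than any power of $t$. We then remove the errors by solving backwards from $t=\infty$.

The difficulty is that the geometry degenerates, so every elliptic estimate loses powers of $t$. If such a power entered a Gronwall inequality, it would produce a growth like $\exp(t^\ell)$, which the errors cannot beat. We show in Sections \ref{S3} and \ref{S4} that the linearized equations have the form
\[
\p_t(\MM U)+\omega U+\Aa U=\mathsf f,\qquad |\dot\MM|\le C\MM/t .
\]
Here $\Aa$ and $\omega$ are skew-adjoint and independent of time, and $\Aa$ commutes with all tangential Lie derivatives. All the degeneracy is in the multiplication operator $\MM$. The differentiated equations then form a triangular system, and powers of $t$ occur only off its diagonal.

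The total power of $t$ that we lose grows with the number of derivatives, and we do not track it. Instead we choose a weight $W(t)$ that grows faster than every power of $t$, but so slowly that the errors decay faster than every power of $W$. One factor of $W$ absorbs every loss. The estimates are then tame, and the iteration of Section \ref{S5} converges. Theorem \ref{T2} is proved in Section \ref{S6}, and Theorems \ref{T3} and \ref{T4} in Section \ref{S7}.

\section{Lagrangian coordinates and the formal solution}\label{S2}
On $\Sigma$ we use local coordinates $y^1,\dots,y^m$ with $\det(\p_1\bar y,\dots,\p_m\bar y,N)=1$, and we set $y^n=z$. In these coordinates the volume element and the divergence have their Euclidean form. Indices $A,B$ run from $1$ to $m$, and $a,b$ from $1$ to $n$.

Put $\tau=1/t$. For $(X,H)$ of the form \eqref{sheet} we have
\begin{equation}\label{dX}
\p X=\mathsf E\,\mathrm{diag}(t,\dots,t,t^{-m}),\qquad
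\mathsf E_A=\p_A\bar y+\tau\p_AY+\tau^n\p_A\Xi,\qquad \mathsf E_n=\p_z\Xi ,
\end{equation}
where $\mathsf E_a$ are the columns of $\mathsf E$. Also $\ddot X=\tau^{m+2}\mathcal T\Xi$, where $\mathcal T=(m+\tau\p_\tau)(n+\tau\p_\tau)$. Therefore
\begin{align}
F_A&=\tau^n\big[\mathsf E_A\cdot\mathcal T\Xi+\tau^n\p_A(r\eta)\big],\label{f1}\\
F_n&=\tau^{2n}\big[\p_z\Xi\cdot\mathcal T\Xi+\p_z(r\eta)\big],\label{f2}\\
G&=\log\det\mathsf E+e(\ep\tau^{2n}r\eta).\label{f3}
\end{align}
The next lemma lets us solve these equations smoothly up to the rim of the sheet.

\begin{lem}\label{division}
For each $\phi\in C^\infty(\bO)$ there are unique $c\in C^\infty(\Sigma)$ and $\psi\in C^\infty(\bO)$ with $\p_z(r\psi)+c=\phi$.
\end{lem}
\begin{proof}
Extend $\phi$ smoothly to $\Sigma\times\RR$. By Whitney's theorem \cite{Wh}, a smooth function that is even in $z$ is a smooth function of $(\bar y,z^2)$. Applying this to the even part of the primitive, and to its odd part divided by $z$, we get
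\[
\int_0^z\phi\,dz'=\phi_0(\bar y,z^2)+z\,\phi_1(\bar y,z^2)
\]
with smooth $\phi_0,\phi_1$. Since $z^2=\beta-r$, the difference $\phi_i(\bar y,z^2)-\phi_i(\bar y,\beta)$ is $r$ times a smooth function. So the primitive equals $c_0(\bar y)+z\,c(\bar y)+r\psi$, and we differentiate in $z$. For uniqueness, note that $c$ must be the mean of $\phi$ over $|z|<\sqrt\beta$, and that $r\psi$ vanishes at $z=-\sqrt\beta$.
\end{proof}

\begin{prop}\label{formal}
There is exactly one pair of formal series $\Xi=\sum\tau^k\Xi_k$, $\eta=\sum\tau^k\eta_k$, with coefficients in $C^\infty(\bO)$, for which \eqref{f1}--\eqref{f3} vanish. We have $\Xi_0=zN$ and $\eta_0=mn/2$. The coefficients are polynomials in $\ep$, and they do not depend on $\ep$ for $k<2n$.
\end{prop}
\begin{proof}
Let $\xi_k=N\cdot\Xi_k$. On $\tau^k$ the operator $\mathcal T$ acts as multiplication by $\lambda_k=(m+k)(n+k)>0$.

At order zero, \eqref{f1} gives $\Xi_0=\xi_0N$, and \eqref{f3} gives $\xi_0=z+c(\bar y)$. Then \eqref{f2} reads $\p_z(r\eta_0)+mn\,c=-mn\,z$. By Lemma \ref{division} its only solution is $c=0$, $\eta_0=mn/2$.

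At order $k\ge1$, the equations \eqref{f1}, \eqref{f3} and \eqref{f2} prescribe, in this order,
\[
\lambda_k\,\p_A\bar y\cdot\Xi_k,\qquad \p_z\xi_k,\qquad \lambda_k\xi_k+\lambda_0z\,\p_z\xi_k+\p_z(r\eta_k)
\]
in terms of the earlier coefficients. The first determines the tangential part of $\Xi_k$. The second determines $\xi_k$ up to a function $c_k(\bar y)$. The third then prescribes $\p_z(r\eta_k)+\lambda_kc_k$, which determines $c_k$ and $\eta_k$ by Lemma \ref{division}. The parameter $\ep$ enters only through the Taylor series of $e(\ep\tau^{2n}r\eta)$.
\end{proof}

By Borel's lemma, any sequence of smooth functions of $(\ep,y)$ is the sequence of Taylor coefficients at $\tau=0$ of a smooth function of $(\ep,\tau,y)$. Hence, given $\ep_0$, there are smooth functions on $[0,\ep_0]\times[0,1]\times\bO$ of the form
\begin{equation}\label{app}
(\Xi^{\rm ap},\eta^{\rm ap})=(\Xi^0,\eta^0)(\tau,y)+\ep\tau^{2n}(\Xi',\eta')(\ep,\tau,y)
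\end{equation}
whose Taylor series are those of Proposition \ref{formal}.

Call a function \emph{rapidly decreasing} if all its derivatives in $(t,y)$ are $O(t^{-\ell})$ for every $\ell$. The errors $F,G$ of \eqref{app} vanish to infinite order at $\tau=0$. So they are rapidly decreasing, uniformly in $\ep$.

\begin{lem}\label{geom}
Let $(X,H)$ have the form \eqref{sheet}, with $\Xi(0,y)=zN$ and $\eta(0,y)=mn/2$. For large $t$ we have $\det\p X\ge\frac12$, $H\ge ct^{-2n}$, $|(\p X)^{-1}|\le Ct^m$, and
\begin{gather}
|\p\dot X(\p X)^{-1}|+|\dot H|/H\le K/t,\qquad H\le K,\label{B1}\\
|X(t,y)-X(t,y')|\ge c\,t^{-m}\,\mathrm{dist}(y,y').\label{emb}
\end{gather}
The constants and the starting time depend only on the final state and on $C^2$ bounds for $\Xi,\eta$. For a sheet, such bounds hold on its whole time interval.
\end{lem}
\begin{proof}
The matrix $\mathsf E$ is smooth in $\tau$, and $\det\mathsf E=1$ at $\tau=0$. By \eqref{dX},
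\[
\p\dot X(\p X)^{-1}=\dot{\mathsf E}\mathsf E^{-1}+t^{-1}\mathsf E\,\mathrm{diag}(1,\dots,1,-m)\,\mathsf E^{-1} .
\]
This and \eqref{sheet} give everything except \eqref{emb}.

For small $\tau$, the map $\Theta_\tau(\bar y,\lambda)=\bar y+\tau Y+\lambda N$ is uniformly bi-Lipschitz on $\Sigma\times[-\lambda_*,\lambda_*]$ for some $\lambda_*>0$. So $t\,\Theta_\tau(\bar y,\tau^nz)$ satisfies \eqref{emb}. It differs from $X$ by $O(t^{-m-1})$ in $C^1(\bO)$, which proves \eqref{emb} for large $t$. The last statement follows by compactness.
\end{proof}

\section{Weighted norms and the linearized equations}\label{S3}
We treat two cases together:
\begin{itemize}
\item[(I)] $I=[T,\infty)$, and we solve from the \emph{starting end} $t=\infty$;
\item[(II)] $I=[T,T_1]$ with $T_1\ge T+1$, and the starting end is $t=T$.
\end{itemize}
Case (II) is needed only for Theorem \ref{T3}. Throughout, $0<\ep\le\ep_0$.

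\subsection{The weight}
\begin{lem}\label{weight}
Given a uniformly rapidly decreasing family $f^\ep$, there is an increasing function $W$ on $[1,\infty)$ such that $W(1)=1$, $\dot W\le W$, and $t^\ell\le C_\ell W$ for every $\ell$, while $W^s\p_{t,y}^jf^\ep$ is bounded uniformly in $\ep$ for all $s,j$.
\end{lem}
\begin{proof}
Choose $1=t_1<t_2<\cdots$ with $t_k\ge k$ such that, for $k\ge2$, we have $|\p_{t,y}^jf^\ep|\le t^{-k^2}$ whenever $j\le k$ and $t\ge t_k$. Let $\dot W/W=k/t$ on $[t_k,t_{k+1})$. Then $W\le t^k$ on this interval, and the claims follow.
\end{proof}

In case (I) we take such a weight, and in case (II) we take $W=1$. For integers $s\ge0$ define
\[
|u|_s=\max_{j\le s}\ \sup_{I\times\bO}W(t)^{s-j}|\p_{t,y}^ju| .
\]
Let $\XX$ be the Fr\'echet space of smooth functions, or tensor fields, for which all these norms are finite. In case (II) we also require that they vanish to infinite order at $t=T$.

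In the Appendix we construct operators $S_\theta:\XX\to\XX$, $\theta\ge1$, such that
\begin{equation}\label{smooth}
|S_\theta u|_{s'}\le C\theta^{s'-s}|u|_s,\qquad |u-S_\theta u|_s\le C\theta^{s-s'}|u|_{s'},\qquad s\le s' ,
\end{equation}
with constants independent of $T$ and $T_1$. Optimizing in $\theta$ gives the interpolation inequality $|u|_{(1-\vartheta)s+\vartheta s'}\le C|u|_s^{1-\vartheta}|u|_{s'}^\vartheta$.

\subsection{Backgrounds}
For any pair $(X,H)$ put
\[
g_{ab}=\p_aX\cdot\p_bX,\qquad \tilde\omega_{ab}=\p_aX\cdot\p_b\dot X-\p_bX\cdot\p_a\dot X .
\]
Then
\begin{equation}\label{curl}
\p_t\tilde\omega_{ab}=\p_bF_a-\p_aF_b .
\end{equation}

A \emph{background} is a smooth pair $(X^{\rm ap},H^{\rm ap})$ on $I$, with $\det\p X^{\rm ap}>0$ and $H^{\rm ap}>0$, such that:
\begin{itemize}
\item[(a)] \eqref{B1} holds with some constant $K$;
\item[(b)] $(\p X^{\rm ap})^{-1}$, $1/H^{\rm ap}$, and each derivative of $X^{\rm ap}$ and $H^{\rm ap}$ are bounded by powers of $t$;
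\item[(c)] the errors $F,G$ belong to $\XX$.
\end{itemize}
By (c) and \eqref{curl}, $\tilde\omega$ has a smooth limit $\omega(y)$ at the starting end. For pairs of the form \eqref{sheet} in case (I), it is the two-form on $\Sigma$ given by $\omega_{AB}=\p_AY\cdot\p_B\bar y-\p_BY\cdot\p_A\bar y$.

We use the following convention on constants. Constants $C,C_s$ and exponents $\ell$ may depend on the order of differentiation, on $\Om,e,\ep_0,W,K$, and on the bounds for $\omega$ and in (b). They never depend on $\ep$. In case (I) they remain valid when $T$ is increased. In case (II) the constants $C,C_s$ may contain a power of $T_1$, but $K$ and the exponents do not depend on $T_1$. So in both cases
\begin{equation}\label{absorb}
t^\ell\le CW(t)\quad\text{on } I .
\end{equation}
We take $C_s$ increasing in $s$. The letter $d$ denotes an integer that depends only on $n$ and is fixed at the end of Section \ref{S4}. The constant $C_s$ will involve at most $s+2d$ derivatives of the background.

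For $u\in\XX$ let $(X,H)=(X^{\rm ap},H^{\rm ap})+u$ and $\Phi(u)=(F,G)$. We always assume
\begin{equation}\label{small}
|u|_d\le1/C_0 .
\end{equation}
Then the derivatives of $u$ of order at most two are bounded by $1/(C_0W)$. By (b) and \eqref{absorb}, if $C_0$ is large, the matrix $(\p X^{\rm ap})^{-1}\p X$ is uniformly close to the identity, $H/H^{\rm ap}$ is uniformly close to $1$, and $(X,H)$ satisfies \eqref{B1} with $K$ replaced by $4K+1$. The limit $\omega$ does not depend on $u$.

\subsection{Linearization}
Let $\varphi=(\xi,q/r)\in\XX$ be a variation of $(X,H)$. Thus $q$ is the variation of $h$, and $q|_{\p\Om}=0$. Put
\[
\zeta=(\p X)^{-1}\xi,\qquad \pi=q-\zeta\cdot\nabla h,\qquad \varsigma=e'(\ep h).
\]
The variation of $F_a$ is
\[
\p_aX\cdot\ddot\xi+\p_a\xi\cdot\ddot X+\p_aq
=\p_t(\p_aX\cdot\dot\xi-\p_a\dot X\cdot\xi)+\p_a(q+\xi\cdot\ddot X).
\]
The first bracket is $(g\dot\zeta+\tilde\omega\zeta)_a$, and the second is $\pi+\zeta\cdot F$. The variation of $\log\det\p X$ is $\di\zeta+\zeta\cdot\nabla\log\det\p X$, and $\nabla\log\det\p X=\nabla G-\ep\varsigma\nabla h$. Hence
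\begin{equation}\label{lin}
\Phi'(u)\varphi=L(u)\varphi+\Big(\p_t\big((\tilde\omega-\omega)\zeta\big)+\nabla(\zeta\cdot F),\ \ \zeta\cdot\nabla G\Big),
\end{equation}
where
\begin{equation}\label{L}
L(u)\varphi=\big(\p_t(g\dot\zeta)+\omega\dot\zeta+\nabla\pi,\ \ \di\zeta+\ep\varsigma\pi\big).
\end{equation}
Let $\nu$ be the exterior unit normal of $\p\Om$. The condition $q|_{\p\Om}=0$ is equivalent to
\begin{equation}\label{bc}
\mathsf b\,\pi=\zeta\cdot\nu\quad\text{on }\p\Om,\qquad \mathsf b=\frac1{H|\nabla r|}>0 .
\end{equation}

\begin{lem}\label{nonlin}
Suppose that $u$ and $u+\varphi$ satisfy \eqref{small}, and let $\mathcal R=\Phi(u+\varphi)-\Phi(u)-L(u)\varphi$. Then
\begin{gather}
|\Phi(u)|_s\le|\Phi(0)|_s+C_s|u|_{s+d},\label{n1}\\
|L(u)\varphi|_0\le C|\varphi|_d,\qquad |\mathcal R|_0\le C\big(|\Phi(u)|_d+|\varphi|_d\big)|\varphi|_d .\label{n2}
\end{gather}
If $u=0$, then also
\begin{equation}\label{n3}
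|\mathcal R|_s\le C_s\big(|\Phi(0)|_{s+d}+|\varphi|_{s+d}\big)|\varphi|_{s+d}.
\end{equation}
\end{lem}
\begin{proof}
The map $F$ is a quadratic polynomial in the derivatives of $(X,H)$. The increment of $G$ is
\[
\log\det\big((\p X^{\rm ap})^{-1}\p X\big)+e(\ep h)-e(\ep h^{\rm ap}),
\]
and the matrix here is close to the identity. Apply the usual product and composition estimates in $C^j$ on time intervals of length one, on which $W$ varies by a bounded factor. They bound the $C^j$ norm of $\Phi(u)-\Phi(0)$ by $Ct^\ell\|u\|_{C^{j+2}}$, and they bound the Taylor remainder quadratically in the same way. By \eqref{absorb} the factor $t^\ell$ costs one unit of $s$. This proves \eqref{n1}, and likewise the first bound in \eqref{n2}.

Besides the Taylor remainder, $\mathcal R$ contains only the last term of \eqref{lin}. By \eqref{curl}, $\tilde\omega-\omega$ is the time integral of derivatives of $F$, taken from the starting end. So this term is bilinear in $\Phi(u)$ and $\varphi$, and the remaining bounds follow.
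\end{proof}

\section{Energy estimates for the linearized equations}\label{S4}
\begin{prop}\label{tame}
Assume \eqref{small}. For every $f\in\XX$ there is exactly one $\varphi\in\XX$ with $L(u)\varphi=f$, and
\begin{equation}\label{tameest}
|\varphi|_s\le C_s\big(|f|_{s+d}+|u|_{s+d}|f|_0\big).
\end{equation}
\end{prop}

\subsection{Reduction to a symmetric system}
Write $f=(f',\gamma)$. The vector field $\zeta_0=(\int_0^z\gamma\,dz')\,\p_z$ has divergence $\gamma$. Set $w=\p_t(\zeta-\zeta_0)$. Then $L(u)\varphi=f$ and \eqref{bc} become
\begin{align}
\p_t(gw)+\omega w+\nabla\pi&=f_1:=f'-\p_t(g\dot\zeta_0)-\omega\dot\zeta_0&&\text{in }\Om,\label{L1}\\
\ep\,\p_t(\varsigma\pi)+\di w&=0&&\text{in }\Om,\label{L2}\\
\p_t(\mathsf b\pi)-w\cdot\nu&=f_3:=\dot\zeta_0\cdot\nu&&\text{on }\p\Om.\label{L3}
\end{align}
Conversely, we recover the original equations by integrating from the starting end. Put
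\[
\varpi=\sqrt\ep\,\pi,\qquad U=(w,\varpi,\pi|_{\p\Om}),\qquad \MM=\mathrm{diag}(g,\varsigma,\mathsf b),\qquad \mathsf f=(f_1,0,f_3).
\]
In the Hilbert space $\mathsf H=L^2(\Om;T\Om)\times L^2(\Om)\times L^2(\p\Om)$ the system reads
\begin{equation}\label{sym}
\p_t(\MM U)+\omega U+\Aa U=\mathsf f,\qquad \Aa U=(\nabla\pi,\ \ep^{-1/2}\di w,\ -w\cdot\nu),
\end{equation}
where $\omega$ acts on the first component only.

The operator $\mathcal G:(\sqrt\ep\,\pi,\pi|_{\p\Om})\mapsto\nabla\pi$, defined for $\pi\in H^1(\Om)$, is closed and densely defined. By the divergence theorem, $\Aa=\left(\begin{smallmatrix}0&\mathcal G\\-\mathcal G^*&0\end{smallmatrix}\right)$. So $\Aa$ is skew-adjoint.

Let $\Lambda_k=1+|u|_{k+4}$. By interpolation, $\Lambda_j\Lambda_k\le C\Lambda_{j+k}$. By \eqref{B1}, (b) and the product and composition estimates,
\begin{equation}\label{coef}
\pm\dot\MM\le\frac{K'}t\MM,\qquad |\MM^{-1}|\le Ct^\ell,\qquad |\p_{t,y}^j\MM|+|\p_y^j\omega|\le Ct^\ell\Lambda_k\quad(j\le k+1).
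\end{equation}
The first inequality is one of quadratic forms, and $K'$ depends only on $K,e,\ep_0,\Om$. For the entry $g$ it follows from
\[
\dot g(w,w)=2\,(\p X\,w)\cdot\big(\p\dot X(\p X)^{-1}\big)(\p X\,w).
\]

We need a notation that ignores powers of $t$. Let $I_t$ be the part of $I$ between $t$ and the starting end. For nonnegative functions of time write
\[
\phi\preceq\psi\qquad\text{if}\qquad \phi(t)\le C\sup_{t'\in I_t}(t')^\ell\psi(t')\quad\text{for some }C,\ell .
\]
This relation is transitive, and $t^\ell\psi\preceq\psi$. Suppose that $\phi$ vanishes at the starting end, faster than every power of $t$ in case (I). Then
\begin{equation}\label{gron}
|\dot\phi|\le K''\phi/t+\psi\quad\Longrightarrow\quad\phi\preceq\psi ,
\end{equation}
provided that $K''$ does not depend on $T_1$. Indeed, in case (I) we have $\phi(t)\le\int_t^\infty(t'/t)^{K''}\psi(t')\,dt'$, and in case (II) we have $\phi\le T_1^{K''+1}\sup_{I_t}\psi$. In particular, the time primitive $\hat w$ that vanishes at the starting end satisfies $\|\hat w\|_{L^2}\preceq\|w\|_{L^2}$.

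Let $\|\cdot\|_k$ be the sum of the $L^2$ norms, at time $t$, of all derivatives in $(t,y)$ of order at most $k$. For $f_3$ these are taken on $\p\Om$. Put
\[
\BB_s(t)=\sum_{k\le s}\Lambda_{s-k}\|\mathsf f(t)\|_k,\qquad\text{so that}\qquad \Lambda_j\BB_s\le C\BB_{s+j}.
\]
In the next two subsections, $U$ is a smooth solution that is rapidly decreasing in case (I), and vanishes to infinite order at $T$ in case (II).

\subsection{Tangential derivatives}\label{tang}
Fix finitely many smooth vector fields that generate, over $C^\infty(\bO)$, all vector fields tangent to $\p\Om$. Regard $w$ as the $(n-1)$-form $\iota_w\,dy$, and $\pi$ as a function. Regard the three rows of \eqref{sym} as a one-form, an $n$-form, and an $(n-1)$-form on $\p\Om$. Then $\Aa$ consists of exterior derivatives and a restriction to the boundary. So it commutes with the Lie derivative $\mathcal L_Z$ along each of our fields, and with pullback by the flow of $Z$. In components, $\mathcal L_Z$ is $Z$ plus a fixed smooth matrix.

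Let $\mathcal L^\alpha$ be a product of $|\alpha|$ such Lie derivatives, and let $U_{i,\alpha}=\p_t^i\mathcal L^\alpha U$. We claim that
\begin{equation}\label{tanest}
\|U_{i,\alpha}\|_{\mathsf H}\preceq\BB_s,\qquad s=i+|\alpha| .
\end{equation}
We use induction on $i+2|\alpha|$. Differentiating \eqref{sym} gives
\[
\p_t(\MM U_{i,\alpha})+i\,\dot\MM U_{i,\alpha}+\omega U_{i,\alpha}+\Aa U_{i,\alpha}=\p_t^i\mathcal L^\alpha\mathsf f+\mathcal C .
\]
Each term of $\mathcal C$ contains some $U_{i',\alpha'}$, where either $\alpha'=\alpha$ and $i'<i$, or $|\alpha'|<|\alpha|$ and $i'\le i+1$. In both cases $i'+2|\alpha'|<i+2|\alpha|$, and $s'=i'+|\alpha'|\le s$. The coefficient of this term is a derivative of $\MM$ or $\omega$ of order at most $s-s'+1$. By \eqref{coef} and the induction hypothesis, the norm of the term is $\preceq\Lambda_{s-s'}\BB_{s'}\le C\BB_s$.

Since $\omega$ and $\Aa$ are skew,
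\[
\frac12\frac d{dt}\la\MM U_{i,\alpha},U_{i,\alpha}\ra+\Big(i+\frac12\Big)\la\dot\MM U_{i,\alpha},U_{i,\alpha}\ra
=\la\p_t^i\mathcal L^\alpha\mathsf f+\mathcal C,\,U_{i,\alpha}\ra .
\]
Now \eqref{tanest} follows from \eqref{coef} and \eqref{gron}, applied to $\phi=\la\MM U_{i,\alpha},U_{i,\alpha}\ra^{1/2}$.

\subsection{Normal derivatives}\label{norm}
We show next that
\begin{equation}\label{full}
\|(w,\varpi)\|_s\preceq\BB_s .
\end{equation}
Away from the boundary this is contained in \eqref{tanest}. Near a boundary point, choose new coordinates in which the volume element is Lebesgue measure and $\p\Om=\{y^n=0\}$. By \eqref{L1} and \eqref{L2},
\begin{equation}\label{alg}
\p_n\varpi=\sqrt\ep\,\big(f_1-\p_t(gw)-\omega w\big)_n,\qquad \p_nw^n=-\p_Aw^A-\sqrt\ep\,\p_t(\varsigma\varpi).
\end{equation}
Integrating \eqref{L1} in time shows that $gw+\omega\hat w-\hat f_1$ is a gradient. Hence
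\[
\p_n(gw+\omega\hat w-\hat f_1)_A=\p_A(gw+\omega\hat w-\hat f_1)_n .
\]
For $\chi^B=\p_n\hat w^B$ this is an ordinary differential equation in time,
\begin{equation}\label{ode}
g_{AB}\dot\chi^B+\omega_{AB}\chi^B=\mathcal K_A .
\end{equation}
The right side consists of first derivatives of $\hat f_1$, of $g$ times $\p_nw^n$ and $\p_Aw$, of $\omega$ times $\p_n\hat w^n$ and $\p_A\hat w$, and of the terms $(\p g)w$ and $(\p\omega)\hat w$.

We prove that each derivative of $(w,\varpi)$ of order $s$, containing $l$ factors $\p_n$, has $L^2$ norm $\preceq\BB_s$. We use induction on $l$ and, for fixed $l$, on $s$. The case $l=0$ is \eqref{tanest}.

Let $D$ be a derivative in $(t,y)$ of order $s-1$ with $l-1$ factors $\p_n$. Apply $D$ to \eqref{alg}. On the right, $(w,\varpi)$ carries at most $l-1$ normal derivatives. If $j$ derivatives fall on a coefficient, at most $s-j$ fall on $(w,\varpi)$, so that term is $\preceq\Lambda_j\BB_{s-j}$. Thus $D\p_n\varpi$ and $D\p_nw^n$ satisfy the required bound.

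Now apply $D$ to \eqref{ode}. We get
\[
g_{AB}\,\p_tD\chi^B+\omega_{AB}D\chi^B=\mathcal K_A' .
\]
Apart from the derivatives of $\hat f_1$, every term of $\mathcal K'$ either has just been estimated, or has fewer than $l$ normal derivatives on $w$ or $\hat w$, or has $l$ normal derivatives and order less than $s$. So $\|\mathcal K'\|_{L^2}\preceq\BB_s$.

The matrix $(\omega_{AB})$ is skew, and the minor $(g_{AB})$ inherits \eqref{coef} from $g$. Applying \eqref{gron} to $(\int g_{AB}D\chi^AD\chi^B)^{1/2}$ gives $\|D\chi\|_{L^2}\preceq\BB_s$. The equation then gives the same bound for $\p_tD\chi^B=D\p_nw^B$. This proves \eqref{full}.

We still need $\pi$ without the factor $\sqrt\ep$. Equation \eqref{L1} expresses $\nabla\pi$ in terms of $w$, and \eqref{tanest} bounds the boundary values of $\p_t^i\pi$. Since $\|\pi\|_{L^2(\Om)}\le C\|\nabla\pi\|_{L^2(\Om)}+C\|\pi\|_{L^2(\p\Om)}$, we obtain
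\begin{equation}\label{full2}
\|(w,\pi)\|_s\preceq\BB_{s+1},
\end{equation}
uniformly in $\ep$.

\subsection{Existence of smooth solutions}
In case (I), suppose first that $\mathsf f=0$ for $t\ge T'$, and solve backwards from $T'$ with zero data. In case (II), solve forwards from $T$ with zero data.

Replace $\Aa$ by its bounded spectral truncations, which are again skew-adjoint. Then \eqref{sym} is an ordinary differential equation in $\mathsf H$. Its solutions satisfy \eqref{tanest} with $|\alpha|=0$, uniformly in the truncation. A weak limit is a solution $U\in C^\infty(I;\mathsf H)$ of \eqref{sym}, with values in the domain of $\Aa$. This step uses only that $\mathsf f\in C^\infty(I;\mathsf H)$ vanishes to infinite order at the initial time.

Let a superscript $\lambda$ denote pullback by the flow of a tangential field $Z$. The quotient $(U^\lambda-U)/\lambda$ solves \eqref{sym} with right side
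\[
\frac{\mathsf f^\lambda-\mathsf f}\lambda-\p_t\Big(\frac{\MM^\lambda-\MM}\lambda U^\lambda\Big)-\frac{\omega^\lambda-\omega}\lambda U^\lambda .
\]
This is bounded in $C^k(I;\mathsf H)$ for every $k$ as $\lambda\to0$. Hence $\mathcal L_ZU\in C^\infty(I;\mathsf H)$, and it solves the differentiated equation. Repeating the argument for that equation gives all tangential derivatives.

The identities of Section \ref{norm} hold in the sense of distributions. The induction there shows that all derivatives of $(w,\varpi)$ are in $L^2$; here we use that \eqref{ode} is an ordinary differential equation in $t$ with smooth coefficients and zero data. So the solution is smooth.

For a general $\mathsf f$ in case (I), cut off $\mathsf f$ smoothly between $T'$ and $T'+1$. By \eqref{full2}, the corresponding solutions converge as $T'\to\infty$ to a rapidly decreasing solution.

\subsection{Proof of Proposition \ref{tame}}
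Set $\zeta=\zeta_0+\hat w$, $\xi=\p X\,\zeta$ and $q=\pi+\zeta\cdot\nabla h$. By \eqref{bc}, $q$ vanishes on the boundary, so dividing it by $r$ costs one derivative. Let $\|\cdot\|_{C^k}$ count derivatives in $(t,y)$ at time $t$. By \eqref{full2} and the Sobolev inequality on $\Om$, there is $d_1=d_1(n)$ such that
\[
\|\varphi\|_{C^j}\preceq\sum_{k\le j+d_1}\Lambda_{j+d_1-k}\|f\|_{C^k}.
\]
Multiply by $W(t)^{s-j}$. Since $W(t)\le W(t')$ for $t'\in I_t$, the bound \eqref{absorb} and interpolation give
\[
|\varphi|_s\le C\sum_{j\le s}\ \sum_{k\le j+d_1}\Lambda_{j+d_1-k}\,|f|_{s-j+k+1}
\le C\big(|f|_{s+d_1+1}+\Lambda_{s+d_1+1}|f|_0\big).
\]
This is \eqref{tameest} for any $d\ge d_1+5$. We fix such a $d$, large enough also for Lemma \ref{nonlin}. The estimate applies to every solution in $\XX$, which gives uniqueness.\qed

\section{Global solutions of the Euler equations}\label{S5}
\subsection{The iteration}
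\begin{prop}\label{NM}
Let $s_1=25d$. Suppose that $|\Phi(0)|_{s_1}\le\delta$, where $\delta^{-1}$ exceeds a certain fixed power of $2+C_{s_1}$. Then there is $u\in\XX$ with $\Phi(u)=0$, $|u|_{2d}\le1/C_0$, and
\[
|u|_s\le K_s\,\delta^{3/8}\qquad(s\ge d).
\]
The numbers $K_s$ depend only on the constants $C_{s'}$ and on bounds for the norms $|\Phi(0)|_{s'}$.
\end{prop}
\begin{proof}
Let $\theta_0=\delta^{-1/(10d)}$ and $\theta_{k+1}=\theta_k^{3/2}$. Starting from $u_0=0$, define
\[
\Phi_k=\Phi(u_k),\qquad L(u_k)\varphi_k=-\Phi_k,\qquad u_{k+1}=u_k+S_{\theta_k}\varphi_k .
\]
We prove by induction that
\begin{equation}\label{ind}
|u_k|_{2d}\le1/C_0,\qquad |\Phi_k|_0\le\theta_k^{-10d},\qquad 1+|u_k|_{s_1}\le\theta_k^{5d}.
\end{equation}
In this induction, $C$ and $K_{s_1}$ are bounded by fixed powers of $2+C_{s_1}$, and $\theta_0$ is larger than such a power.

Assume \eqref{ind} up to step $k$. By \eqref{n1} and \eqref{tameest},
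\begin{equation}\label{high}
|\varphi_k|_{s-2d}\le K_s(1+|u_k|_s),\qquad s\ge2d .
\end{equation}
After enlarging $K_s$, this gives $1+|u_{k+1}|_s\le K_s\theta_k^{2d}(1+|u_k|_s)$. Since $\theta_0\cdots\theta_k\le\theta_{k+1}^2$,
\begin{equation}\label{high2}
1+|u_{k+1}|_s\le K_s^{k+1}\theta_{k+1}^{4d}.
\end{equation}
As $\theta_{k+1}\ge\theta_0^{k+1}$, the third bound in \eqref{ind} holds at step $k+1$.

By \eqref{n1} and interpolation,
\[
|\Phi_k|_{2d}\le C|\Phi_k|_0^{9/10}|\Phi_k|_{20d}^{1/10}\le C\theta_k^{-17d/2}.
\]
Hence $|\varphi_k|_d\le C\theta_k^{-17d/2}$ and $|u_{k+1}-u_k|_{2d}\le C\theta_k^{-15d/2}$. Summing these increments gives the first bound in \eqref{ind}.

By \eqref{high} with $s=s_1$, we have $|(S_{\theta_k}-1)\varphi_k|_d\le C\theta_k^{-22d+5d}$. Also $\Phi_{k+1}=L(u_k)(S_{\theta_k}-1)\varphi_k+\mathcal R$. So \eqref{n2} gives
\[
|\Phi_{k+1}|_0\le C\theta_k^{-17d}\le\theta_k^{-15d}=\theta_{k+1}^{-10d}.
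\]
This completes the induction.

For any $s\ge d$, \eqref{high2} implies $|u_k|_{4s}\le K'_s\theta_k^{5d}$ for all $k$. Therefore
\[
|u_{k+1}-u_k|_s\le C|u_{k+1}-u_k|_0^{3/4}|u_{k+1}-u_k|_{4s}^{1/4}\le K_s''\theta_k^{-15d/4}.
\]
So $u_k$ converges in $\XX$ to a zero of $\Phi$. The stated bound follows because $\theta_0^{-15d/4}=\delta^{3/8}$.
\end{proof}

\subsection{Proof of Theorem \ref{T1}: existence}
Take $\ep_0=1/\kk_0$, and define $(X^{\rm ap},H^{\rm ap})$ by \eqref{sheet} and \eqref{app}. Choose $W$ by Lemma \ref{weight}, applied to the errors. By Lemma \ref{geom}, this is a background on some $[T_*,\infty)$, uniformly in $\ep$.

On $[T,\infty)$ with $T\ge T_*$ the constants are the same, while $|\Phi(0)|_{s_1}\le C/W(T)$. So for large $T$, Proposition \ref{NM} gives a solution $u^\ep$ for every $\ep\in(0,\ep_0]$, and these solutions are bounded in $\XX$.

A rapidly decreasing function of $t$ is a smooth function of $\tau$ that vanishes to infinite order at $\tau=0$. Hence the solutions have the form \eqref{sheet}, with $\Xi$ and $\eta$ bounded in $C^\infty$ uniformly in $\ep$. A subsequence converges as $\ep\to0$ to an incompressible solution of the same form. After increasing $T$, Lemma \ref{geom} shows that all of these are sheets.

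\subsection{Proof of Theorem \ref{T1}: uniqueness}
Let $\kk<\infty$, and consider two sheets on $[T,\infty)$ with the same final state. By Proposition \ref{formal} their difference $u$ is rapidly decreasing. Choose $W$ so that $u\in\XX$, and use one of the sheets as the background. Then $\Phi(0)=\Phi(u)=0$.

Let $\phi(T')$ be the norm $|u|_{8d}$ taken on $[T',\infty)$. If $\phi(T')$ is small, then \eqref{tameest}, \eqref{n3} and interpolation give, on that interval,
\[
|u|_0\le C|u|_{2d}^2\le C|u|_0^{3/2}|u|_{8d}^{1/2}\le C\,\phi(T')\,|u|_0 ,
\]
with $C$ independent of $T'$. So $\phi$ takes no small positive values. It is continuous and tends to $0$ at infinity, so $\phi\equiv0$.

Uniqueness for $\kk=\infty$ follows from Theorem \ref{T2}, which shows that every incompressible sheet is the limit of the compressible ones.\qed

\section{Incompressible limit}\label{S6}
We prove Theorem \ref{T2}. The Taylor series of the given incompressible sheet is that of Proposition \ref{formal} with $\ep=0$. So in \eqref{app} we may take $(\Xi^0,\eta^0)$ to be the functions that belong to this sheet.

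For these functions, $\det\mathsf E$ and $\eta$ are positive on the compact set $[0,1/T]\times\bO$. The same is then true of \eqref{app} for small $\ep$. The errors $(F,G)$ are smooth in $(\ep,\tau,y)$, vanish at $\ep=0$, and vanish to infinite order at $\tau=0$. So the family $\ep^{-1}(F,G)$ is uniformly rapidly decreasing, and we choose $W$ for it. We have obtained a background on the whole interval $[T,\infty)$, with
\[
|\Phi(0)|_s\le C_s\ep\qquad\text{for all }s .
\]

For small $\ep$, Proposition \ref{NM} gives a solution with $|u|_s\le C_s\ep^{3/8}$ for all $s$. Now $L(0)u=-\Phi(0)-\mathcal R$. By \eqref{tameest} and \eqref{n3},
\[
|u|_s\le C_s\big(\ep+|u|_{s+2d}^2\big).
\]
Using this twice improves the exponent from $3/8$ to $3/4$, and then to $1$. Since
\[
(X^\kk-X^\infty,\ H^\kk-H^\infty)=\ep\big(t^{-m-2n}\,\Xi',\ t^{-4n}\eta'\big)+u ,
\]
we obtain \eqref{rate}. Finally, $X^\infty$ satisfies \eqref{emb} and $H^\infty\ge ct^{-2n}$ on $[T,\infty)$. By \eqref{rate}, the same holds for $(X^\kk,H^\kk)$ when $\kk$ is large. So this solution is a sheet.\qed

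\section{The initial value problem}\label{S7}
\subsection{Proof of Theorem \ref{T3}}
Take $s_*=s_1+2d$, and let $c_j=(X_j,H_j)-\p_t^j(X^\kk,H^\kk)(T)$. Let $\chi_0$ be a smooth cutoff that equals $1$ near $0$ and is supported in $(-1,1)$. Set
\[
(X^{\rm ap},H^{\rm ap})=(X^\kk,H^\kk)+\sum_{j\ge0}\chi_0\Big(\frac{t-T}{\lambda_j}\Big)\frac{(t-T)^j}{j!}\,c_j .
\]
Here $\lambda_j=1$ for $j\le s_*$. For $j>s_*$ we take $\lambda_j\le1$ so small that the $j$th term has $C^{j-1}$ norm at most $2^{-j}\delta$. The sum is then smooth, vanishes for $t\ge T+1$, and is $O(\delta)$ in $C^{s_*}$.

The errors of this pair vanish to infinite order at $t=T$, by the definition of $X_j,H_j$. They also vanish for $t\ge T+1$, and they are $O(\delta)$ in $C^{s_1}$. So for small $\delta$ we have a background in case (II) on every interval $[T,T_1]$. The constant $K$, and the bounds on its derivatives of order at most $s_*$, do not depend on $\kk$, $T_1$ or the data.

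Thus $C_{s_1}\le CT_1^\ell$, where now $C$ and $\ell$ are independent of $\kk$, $T_1$ and the data. We may also take $C_0$ to be a large multiple of a power of $T_1$, so that \eqref{small} preserves \eqref{emb} and the positivity of $H$. The hypothesis of Proposition \ref{NM} holds for $T_1=\delta^{-\mu}$ if $\mu$ and $\delta_0$ are small. The resulting $u$ vanishes to infinite order at $t=T$, so the solution has the given data.\qed

\subsection{Global spherical shells}
We turn to Theorem \ref{T4}. Write $\la\cdot\ra$ for the mean over $z\in[-1,1]$, and $\|\cdot\|$ for the $L^2$ norm in $z$. Regard $p$ as a decreasing function of $J\in[1/M,1]$. Then $Q(J)=\int_J^1p\,dJ'$ is uniformly convex, is comparable to $(1-J)^2$, and satisfies $Q\le p$. The energy is $E=\la\frac12\dot R^2+Q\ra$.

The key point is that the thickness of a global shell, measured in mean square, is a convex function of time. This leaves no room for a sound wave.

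\begin{lem}\label{shell}
A global shell with $E>0$ satisfies, with $V=\sqrt{2E}$ and after a time translation,
\[
\sup_z|R-Vt|\to0,\qquad \la\dot R\ra\to V,\qquad E_1:=\big\la\tfrac12(\dot R-\la\dot R\ra)^2+Q\big\ra\le Ct^{-2n}.
\]
\end{lem}
\begin{proof}
Integration by parts in \eqref{rad} gives
\begin{equation}\label{mom}
\la\ddot R\ra=m\la pJ/R\ra\ge0,\qquad \frac{d^2}{dt^2}\la\tfrac12R^2\ra=\la\dot R^2+npJ\ra\ge cE .
\end{equation}
Also $0<\p_z(R^n)\le n$. It follows that, for large $t$, we have $R\ge ct$ and $|R-\la R\ra|\le Ct^{-m}$. The mean velocity $\la\dot R\ra$ is nondecreasing and at most $\sqrt{2E}$. So it has a limit $V>0$.

Let $\mathcal I=\frac12\la(R-\la R\ra)^2\ra$ and $\mathcal S=\la(\dot R-\la\dot R\ra)^2+p\ra$. For large $t$,
\[
\ddot{\mathcal I}=\big\la(\dot R-\la\dot R\ra)^2\big\ra+\Big\la pJ\Big(1+m\frac{R-\la R\ra}R\Big)\Big\ra\ge c\,\mathcal S .
\]
So $\mathcal I$ is convex, and $0\le\mathcal I\le Ct^{-2m}$. Hence $0\le-\dot{\mathcal I}(t)\le2\mathcal I(t/2)/t$, and
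\[
\int_t^\infty\mathcal S\,dt'\le Ct^{1-2n}.
\]
By \eqref{mom}, $0\le V-\la\dot R\ra\le Ct^{-2n}$. Thus $\la R\ra-Vt$ has a limit, which a time translation makes zero.

Finally, $E_1=E-\frac12\la\dot R\ra^2$ is at most $\mathcal S$, so it is integrable in time. This forces $E=V^2/2$, and then $E_1\le Ct^{-2n}$.
\end{proof}

\subsection{Proof of Theorem \ref{T4}}
Apply Theorem \ref{T1} with $\Sigma=\{|\bar y|=V\}$, $\beta=V^{-2m}$ and $Y=0$. By uniqueness, the sheet is equivariant under the orthogonal group. After rescaling $\bar y$ and $z$, it is therefore a global shell $\tilde R$ with energy $E=V^2/2$. By \eqref{sheet},
\[
\tilde R-Vt\to0,\qquad \dot{\tilde R}\to V,\qquad |\ddot{\tilde R}|+|\p_t\tilde J|\le Ct^{-2}.
\]
This proves existence.

Let $R$ be any global shell with energy $E$, translated as in Lemma \ref{shell}. For large $t$ put
\[
\xi=R-\tilde R,\qquad \sigma=\frac{R^n-\tilde R^n}n,\qquad k=\frac{\tilde R}R,\qquad w=R^{-m}\dot\sigma=\dot R-k^m\dot{\tilde R}.
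\]
Then $\p_z\sigma=J-\tilde J$ and $k-1=O(|\xi|/t)$. Define
\[
\mathcal E=\big\la\tfrac12w^2+Q(J)-Q(\tilde J)+\tilde p\,(J-\tilde J)\big\ra+\la\xi\ra^2 .
\]
This is comparable to $\|w\|^2+\|\p_z\sigma\|^2+\la\xi\ra^2$, and $\mathcal E\to0$ by Lemma \ref{shell}.

The function $\xi$ is $\sigma$ times a positive factor comparable to $t^{-m}$, and $|\sigma-\la\sigma\ra|\le C\|\p_z\sigma\|$. Hence $|\xi|\le C|\la\xi\ra|+C\|\p_z\sigma\|$. Since $\dot\xi=w+O(|\xi|/t)$, we get
\begin{equation}\label{xi}
\|\xi\|+\|\dot\xi\|\le C\mathcal E^{1/2}.
\end{equation}

Subtracting the two equations \eqref{rad} gives $\ddot R-k^{-m}\ddot{\tilde R}=-R^m\p_z(p-\tilde p)$. Differentiating the definition of $w$, we find
\[
\dot w=-R^m\p_z(p-\tilde p)+\frac{mk^m\dot{\tilde R}}R\,w+(k^{-m}-k^m)\ddot{\tilde R}+\frac{mk^m\dot{\tilde R}^2}{\tilde R}(k^n-1).
\]
The coefficient of $w$ is positive, and the last two terms are $O(t^{-2}|\xi|)$. Multiply by $w$ and integrate by parts. By \eqref{xi},
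\[
\frac d{dt}\la\tfrac12w^2\ra\ge\big\la(p-\tilde p)\,\p_t(J-\tilde J)\big\ra-Ct^{-2}\mathcal E .
\]
On the other hand,
\[
\p_t\big[Q(J)-Q(\tilde J)+\tilde p\,(J-\tilde J)\big]
=-(p-\tilde p)\,\p_t(J-\tilde J)-\p_t\tilde J\,\big[p-\tilde p-p'(\tilde J)(J-\tilde J)\big],
\]
and the last term is $O(t^{-2}|\p_z\sigma|^2)$.

It remains to estimate $\la\dot\xi\ra$. The two shells have the same energy, so
\[
\tfrac12\la\dot R+\dot{\tilde R}\ra\,\la\dot\xi\ra=\tilde E_1-E_1 .
\]
By Lemma \ref{shell} and \eqref{xi},
\[
|\tilde E_1-E_1|\le C(E_1+\tilde E_1)^{1/2}\big(\|\dot\xi\|+\|\p_z\sigma\|\big)\le Ct^{-n}\mathcal E^{1/2}.
\]
Since $n\ge2$, these estimates add up to
\[
\dot{\mathcal E}\ge-Ct^{-2}\mathcal E .
\]
Thus $\mathcal E(t)\le C\mathcal E(t')$ for all $t'\ge t$. Letting $t'\to\infty$ gives $\mathcal E=0$, so $R=\tilde R$ for large $t$.

For any two global shells, the same computation gives $|\dot{\mathcal E}|\le C\mathcal E$ on compact time intervals, if we bound $\la\dot\xi\ra$ directly by \eqref{xi}. So two shells that agree for large $t$ agree wherever both are defined.

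Finally, suppose that three different velocities with energy $E$ produce global shells from the same position. By what we have proved, one of these shells passes through that position at three different times. The function $\la R\ra$ is convex by \eqref{mom}, so it is constant on an interval. On that interval \eqref{mom} gives $p=0$ and $J=1$. Then $R^m\dot R$ does not depend on $z$, and $\la\dot R\ra=0$ forces $\dot R=0$. Hence $E=0$, a contradiction.\qed

\appendix
\section{Appendix}
\noindent\textbf{List of notations.}
\begin{itemize}
\item $m=n-1$, $\ep=1/\kk$, $\tau=1/t$; $r=\beta-z^2$ is the defining function of $\Om$, and $h=rH$.
\item $\Phi=(F,G)$ is the error in the Euler equations, and $L(u)$ is its approximate linearization.
\item $W$ is the weight, and $|\cdot|_s$ are the norms of $\XX$.
\item $\phi\preceq\psi$ is a bound up to powers of $t$, and $\hat w$ is the primitive from the starting end.
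\end{itemize}

\subsection{Smoothing operators}
For small $\lambda$, the map $(\bar y,z)\mapsto\bar y+\lambda zN$ identifies $\Om$ with a smooth bounded domain in $\RR^n$. It identifies tensor fields with tuples of functions. We use two known facts.
\begin{itemize}
\item There is a linear extension operator from such a domain to $\RR^n$ that is bounded on every $C^k$ \cite{Se}.
\item Every real sequence is the moment sequence of a Schwartz function supported in $[0,\infty)$ \cite{Du}.
\end{itemize}
Let $\psi$ be such a function, with integral $1$ and all higher moments equal to $0$. Extend $u$ in the variable $y$, and in case (II) also by zero for $t<T$. Define
\[
\mathcal J_\theta u(t,y)=\int_{\RR^{n+1}}u\Big(t\pm\frac{\lambda_0}\theta,\ y+\frac{\lambda}\theta\Big)\prod_{i=0}^n\psi(\lambda_i)\,d\lambda_0\,d\lambda ,
\]
with the sign $+$ in case (I) and $-$ in case (II).

This operator uses only values of $u$ at times in $I_t$, where $W\ge W(t)$. Let $\p^{\le j}u$ denote all derivatives of order at most $j$. Integration by parts and Taylor's formula give, for $j\le j'$ and $i\ge0$,
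\[
\sup W^i|\p^{j'}\mathcal J_\theta u|\le C\theta^{j'-j}\sup W^i|\p^{\le j}u|,\qquad
\sup W^i|\p^j(u-\mathcal J_\theta u)|\le C\theta^{j-j'}\sup W^i|\p^{\le j'}u| .
\]
In case (II) we take $S_\theta=\mathcal J_\theta$, which preserves vanishing to infinite order at $T$, and \eqref{smooth} follows.

In case (I), define $t_\theta$ by $W(t_\theta)=\theta$. Let $\chi_\theta(t)$ be a translate of a fixed smooth cutoff, equal to $1$ for $t\le t_\theta$ and to $0$ for $t\ge t_\theta+1$. We take $S_\theta=\chi_\theta\mathcal J_\theta$.

Since $\dot W\le W$, we have $W\le3\theta$ on the support of $\chi_\theta$. So each additional derivative and each additional factor of $W$ costs at most $C\theta$. This is the first inequality in \eqref{smooth}. For the second, write
\[
u-S_\theta u=(1-\chi_\theta)u+\chi_\theta(u-\mathcal J_\theta u).
\]
On the support of the first term we have $W\ge\theta$, and the second term is estimated above.

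\end{document}
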